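\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\pr}{pr}
\renewcommand{\labelenumi}{(\roman{enumi})}

\title{Symplectic waists and torsion in Floer cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a sharp waist inequality for Poisson commuting functions. Given a compact set of spectral capacity $c$ and an involutive map to a $d$-dimensional space, some fiber cannot be separated from the set with Hofer energy less than $c/(d+1)$. Equality is attained for the ball in $\R^{2n}$ for every $d\le n$. The underlying estimate contains the Non-displaceable Fiber Theorem. It also yields Lagrangian barriers in all dimensions, a middle-dimensional non-squeezing theorem for Lagrangian projections, and a maximal fiber inequality on symplectic tori which does not depend on the target. The proof uses the torsion of Floer cohomology over the Novikov ring.
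\end{abstract}

\tableofcontents

\section{Introduction and main results}

\subsection{How big is the big fiber?}

Many theorems produce a large fiber of a map and also say exactly how large it is. By Gromov's waist theorem \cite{Gr03}, a map $S^N\to\R^d$ has a fiber as large as an equatorial $S^{N-d}$. By Rado's theorem \cite{Ra}, a probability measure on $\R^d$ has a point of depth at least $1/(d+1)$, and Karasev \cite{Ka} proved a topological version for maps to arbitrary $d$-dimensional spaces. The symplectic member of this family is due to Entov and Polterovich \cite{EP06}: Poisson commuting functions on a closed symplectic manifold have a non-displaceable common level set.

Dickstein, Ganor, Polterovich and Zapolsky \cite{DGPZ} brought these topological and symplectic phenomena together by means of ideal-valued measures. Their symplectic measure is defined over the Novikov field and vanishes on displaceable sets, so it cannot measure, for instance, a ball in $\R^{2n}$. They ask what can be extracted from the torsion which is lost in passing to the field \cite[Section 1.8.1]{DGPZ}. We show that the torsion gives a sharp waist inequality, with Rado's constant.

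\medskip
Throughout, $(M,\omega)$ is a closed symplectic manifold of dimension $2n$ or the standard $\R^{2n}$. Hamiltonian diffeomorphisms are compactly supported, and $\|\phi\|$ is the Hofer norm, that is, the infimum of $\int_0^1(\max D_t-\min D_t)\,dt$ over Hamiltonians $D$ generating $\phi$. For $K\subset M$ compact and $X\subset M$ closed, the \textbf{separation energy} is
\[
e(K,X)=\inf\{\|\phi\| \mid \phi(K)\cap X=\varnothing\}\in[0,\infty]\,,
\]
and $e(K)=e(K,K)$ is the displacement energy. Let $\sigma(H)$ be the spectral invariant of the fundamental class, recalled in Section \ref{s:cubes}. The \textbf{spectral capacity} of $K$ is
\[
c(K)=\inf_{U\text{ open}\supset K}\ \sup\{\sigma(H)\mid H\in C_c^\infty(U)\}\,.
\]
It dominates the Hofer--Zehnder capacity \cite{FGS,Us}. In particular $c(K)\ge a$ if $K$ contains a symplectic image of the ball $B(a)=\{\pi|z|^2\le a\}$. It is infinite if $M$ is closed and $K$ is heavy in the sense of \cite{EP09}, since then $\sigma(H)\ge\min_KH$.

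\begin{defin}
A smooth map $\Phi\colon M\to P$ to a manifold is \textbf{involutive} if the functions $\rho\circ\Phi$, $\rho\in C_c^\infty(P)$, Poisson commute and have complete Hamiltonian flows. A map $f\colon M\to Y$ to a metric space is involutive if $f=\bar f\circ\Phi$ with $\Phi$ as above and $\bar f$ continuous.
\end{defin}

Completeness is automatic if $\Phi$ is proper, so on closed manifolds this is the definition of \cite{DGPZ}.

\begin{thm}[\textbf{Symplectic waist inequality}]\label{t:waist}
Let $f=\bar f\circ\Phi\colon M\to Y$ be an involutive map to a metric space of covering dimension $d$, and let $K\subset M$ be compact and nonempty.
\begin{enumerate}
\item There is $y\in Y$ with
\[
e\big(K,f^{-1}(y)\big)\ge\frac{c(K)}{d+1}\,.
\]
\item If $\Phi$ is proper and $K=\Phi^{-1}(Q)$ for a compact $Q\subset P$, there is $y\in Y$ with
\[
e\big(K\cap f^{-1}(y)\big)\ge\frac{c(K)}{d+1}\,.
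\]
\end{enumerate}
In both statements $d$ may be replaced by $n$, whatever the dimension of $Y$.
\end{thm}

In (i) there is no relation between $K$ and $f$. Item (ii) with $K=M$ closed is the theorem of Entov and Polterovich. The constant cannot be improved:

\begin{thm}[\textbf{The waist of the ball}]\label{t:ball}
For $1\le d\le n$,
\[
\min_f\ \max_y\ e\big(B(a),f^{-1}(y)\big)=\frac{a}{d+1}\,,
\]
where $f$ runs over involutive maps from $\R^{2n}$ to metric spaces of dimension at most $d$. The minimum is attained by $f=(\pi|z_1|^2,\dots,\pi|z_{d-1}|^2,q_d)$, where $z_j=(q_j,p_j)$. The constant in Theorem \ref{t:waist}(ii) is sharp for $1\le d\le n-1$.
\end{thm}

Infinite capacity gives a new supply of rigid intersections.

\begin{coroll}\label{c:heavy}
Let $M$ be closed. For every heavy set $K$, every involutive map on $M$ has a fiber which cannot be displaced from $K$. Any two involutive maps on $M$ have fibers which cannot be displaced from one another.
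\end{coroll}

\begin{proof}
The first claim is Theorem \ref{t:waist}(i) with $c(K)=\infty$. For the second, take for $K$ a heavy fiber of one of the maps. Such a fiber exists by a theorem of Mak, Sun and Varolg\"une\c s \cite{MSV}.
\end{proof}

For Lagrangian submanifolds with nonzero Floer cohomology, the first claim goes back to Varolg\"une\c s \cite{Va} and Kawasaki \cite{Kaw}.

\subsection{Commuting partitions of unity}

All our results follow from one estimate.

\begin{defin}
A \textbf{commuting partition of unity near $K$ with $m$ layers} is a finite collection of smooth functions $\rho_{j,v}\ge0$ on $M$, where $1\le j\le m$ and $v\in V_j$, such that:
\begin{enumerate}
\item they pairwise Poisson commute and have complete Hamiltonian flows;
\item their sum is at most $1$, and equals $1$ near $K$;
\item for each $j$, the sets $\supp\rho_{j,v}$, $v\in V_j$, are pairwise disjoint.
\end{enumerate}
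\end{defin}

\begin{thm}[\textbf{Main theorem}]\label{t:main}
Let $H\in C_c^\infty(M)$ be nonnegative, and let $(\rho_{j,v})$ be a commuting partition of unity near $K=\supp H$. Then:
\begin{enumerate}
\item $\sigma(H)\le\sum_j\max_v e(K,\supp\rho_{j,v})$;
\item if $H$ commutes with all the $\rho_{j,v}$, then $\sigma(H)\le\sum_j\max_v e(K\cap\supp\rho_{j,v})$.
\end{enumerate}
\end{thm}

A diffeomorphism which separates a compact set from a closed set also separates a neighborhood of the compact set from it. Since $\sigma$ is monotone, (i) gives, for every compact $K$ and every commuting partition of unity near $K$,
\begin{equation}\label{e:cap}
c(K)\le\sum_{j=1}^m\ \max_{v\in V_j}\ e(K,\supp\rho_{j,v})\,.
\end{equation}

\subsection{Lagrangian barriers and Lagrangian shadows}

Let $G_s\subset\R^2$ be a translate of the square grid whose cells have area $s$. A \textbf{Lagrangian grid of size $s$} is a product $\Gamma\subset\R^{2n}$ of $n$ such planar grids. It is a locally finite union of Lagrangian planes.

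\begin{thm}\label{t:grid}
For every compact $K\subset\R^{2n}$ and every Lagrangian grid $\Gamma$ of size $s$,
\[
e(K,\Gamma)\ge c(K)-ns\,.
\]
In particular, $\Gamma$ meets every symplectic ball of capacity greater than $ns$.
\end{thm}

Lagrangian barriers were discovered by Biran \cite{Bi}. In dimension four, Opshtein and Schlenk \cite{OS} obtain the barrier property of grids from a symplectic embedding of their complement into a cylinder.

The work of Guth \cite{Gu} and of Abbondandolo and Matveyev \cite{AM} shows that the volume of a projection of a symplectic ball to a \emph{symplectic} subspace of intermediate dimension can be arbitrarily small. Lagrangian projections, taken together, behave differently. For each of the $2^n$ ways $L$ of selecting one coordinate from every pair $(q_j,p_j)$, let $\pr_L\colon\R^{2n}\to\R^n$ be the corresponding projection.

\begin{thm}[\textbf{Shadow inequality}]\label{t:shadow}
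Every compact $K\subset\R^{2n}$ satisfies
\[
c(K)\le n\Big(\sum_L\Vol_n\big(\pr_LK\big)\Big)^{2/n}.
\]
Consequently:
\begin{enumerate}
\item every symplectic image of $B(a)$ has a projection $\pr_L$ of volume at least $(a/4n)^{n/2}$;
\item if $K$ is covered by Euclidean balls of radii $r_i$, then $c(K)\le 69\,\big(\sum_i r_i^n\big)^{2/n}$.
\end{enumerate}
\end{thm}

A single ball shows that the inequality is optimal up to a factor less than $22$, in every dimension. Item (ii) may be compared with Viterbo's bound for the displacement energy of a closed Lagrangian submanifold in terms of its volume \cite{Vi}. Here the set is arbitrary.

\subsection{Fibers of involutive maps on tori}

Gromov's maximal fiber inequality \cite{Gr10} bounds from below the rank of the restriction of the cohomology of a torus to some fiber. The bound deteriorates as the dimension of the target grows, as does its sharp degree one form for manifold targets, due to Alagalingam \cite{Al}. For involutive maps the target plays no role in degree one.

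Let $M=\R^{2n}/\Z^{2n}$ carry any constant symplectic form. The Poisson bracket of constant $1$-forms makes $H^1(M;\R)$ a symplectic vector space.

\begin{thm}\label{t:torus}
Every involutive map on $M$ has a fiber with a connected component $C$ such that the kernel of $H^1(M;\R)\to\check H^1(C;\R)$ is isotropic. In particular this map has rank at least $n$.
\end{thm}

The rank $n$ is attained by the projection of the standard torus to the $p$-coordinates.

\subsection{Discussion}

\subsubsection{The idea of the proof and its sources}

We switch on two Hamiltonians $h$ and $g$ at different times. The four resulting Floer complexes form a square. The cohomology of its total complex is a torsion module over the Novikov ring, which measures the interaction of $h$ and $g$. It vanishes if no periodic orbit feels both. Its annihilator, as a function of $g$, behaves like an ideal-valued measure: annihilators multiply when layers are added, and they intersect within a layer. Since $h$ and $g$ act at different times, they need not commute. This is why $K$ is arbitrary in Theorem \ref{t:waist}(i).

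Several ingredients are borrowed. Cubes of Floer complexes, and the proof of their acyclicity through solutions of zero energy, are due to Varolg\"une\c s \cite{Va}. Bounding torsion by displacement energy is a classical idea; see \cite{Va} and, for sheaves, Tamarkin \cite{Ta} and Asano--Ike \cite{AI}. The maximum over a layer has a precedent in the max formula of Humili\`ere, Le Roux and Seyfaddini \cite{HLS} for disjoint incompressible Liouville domains. The passage from dimension $d$ to $d+1$ layers is as in \cite{Gr10,Ka,DGPZ}. Ideal-valued quasi-measures over the Novikov ring are discussed by Dickstein and Ganor \cite{DG}. A different quantitative form of the Entov--Polterovich theorem, concerning thickened fibers, is studied in \cite{Di}.

\subsubsection{What remains open}

We do not determine the waist of other domains. For an ellipsoid with capacities $a_1\le\dots\le a_n$, Theorem \ref{t:waist} gives the lower bound $a_1/(d+1)$, while the argument of Section \ref{ss:ball} gives the upper bound $(2/a_1+1/a_2+\dots+1/a_d)^{-1}$. We also do not know whether completeness of the flows can be dropped.

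\medskip\noindent
\textbf{Organization of the paper:} Section \ref{s:cubes} lists the properties of Floer cubes which we need. Section \ref{s:main} derives the Main Theorem from this list. The properties are established in Section \ref{s:props}. The remaining results are proved in Section \ref{s:appl}, which uses no Floer theory beyond the Main Theorem.

\section{Floer cohomology of cubes}\label{s:cubes}

Let $M$ be closed. We follow the conventions of \cite{DGPZ}. Thus $\Lambda$ is the Novikov field over $\mathbb Q$ in the variable $T$, and $\Lambda_{\ge0}$ is its valuation ring. For a nondegenerate Hamiltonian $F$ on $M\times S^1$, the complex $CF(F)$ is the free $\Lambda_{\ge0}$-module on the contractible $1$-periodic orbits. Solutions of Floer equations are weighted by $T$ raised to their topological energy. There is a continuation map $CF(F)\to CF(F')$ whenever $F\le F'$.

The PSS image $1_F\in HF(F)\otimes\Lambda$ of the unit is preserved by continuation maps. Its spectral invariant is
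\[
\ell(F)=\sup\big\{\lambda \mid T^{-\lambda}1_F\in\operatorname{im}\big(HF(F)\to HF(F)\otimes\Lambda\big)\big\}\,.
\]
It is monotone and $1$-Lipschitz in the uniform norm, so it extends to all Hamiltonians. It is unchanged by reparametrization of time, and $\ell(0)=0$. We put $\sigma(H)=-\ell(-H)$. This is the spectral invariant of the fundamental class used in \cite{EP09}; see \cite[Section 2]{MSV}.

For $H\in C_c^\infty(\R^{2n})$ we define $\sigma(H)$ as the upper limit of its spectral invariants on the tori $\R^{2n}/R\Z^{2n}$ as $R\to\infty$. These are in fact eventually constant \cite{GT}, although we will not need this.

Let $F$ be a Hamiltonian and let $u_1,\dots,u_r$ be nonnegative Hamiltonians. The \textbf{vertices} of $(F;u_1,\dots,u_r)$ are the $2^r$ Hamiltonians $F+\sum_{i\in S}u_i$, $S\subset\{1,\dots,r\}$. If they are nondegenerate, their Floer complexes form a cube \cite{Va}. We write $C(F;u_1,\dots,u_r)$ for its total complex, that is, its iterated cone, and $\cH(F;u_1,\dots,u_r)$ for the cohomology of this complex. A loop $x$ \textbf{meets} $u$ if $(x(t),t)\in\supp u$ for some $t$.

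\begin{prop}\label{p:props}
Let $h,g,g',D,u_i$ be nonnegative Hamiltonians, and let $b\ge0$ be a function of time only. Assume that all the vertices below are nondegenerate.
\begin{itemize}
\item \textbf{(localization):} If no $1$-periodic orbit of a vertex meets all of $u_1,\dots,u_r$, then $\cH(F;u_1,\dots,u_r)=0$.
\item \textbf{(subadditivity):} If $T^\lambda$ annihilates $\cH(F;h,g)$ and $T^\mu$ annihilates $\cH(F+g;h,g')$, then $T^{\lambda+\mu}$ annihilates $\cH(F;h,g+g')$.
\item \textbf{(splitting):} If $\cH(F;h,g,g')=0$, then $\cH(F;h,g+g')\cong\cH(F;h,g)\oplus\cH(F;h,g')$.
\item \textbf{(stability):} If $D\le b$ and $\cH(F+D;h,g)=0$, then $T^{\int b}$ annihilates $\cH(F;h,g)$.
\item \textbf{(normalization):} If $T^\lambda$ annihilates $\cH(F;h,b)$ and $\lambda<\int b$, then $\ell(F+h)\le\ell(F)+\lambda$.
\end{itemize}
\end{prop}

\section{Proof of Main Theorem \ref{t:main}}\label{s:main}

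We may assume that the right-hand side is finite. Choose numbers $e_j$ strictly larger than the $j$-th maximum, and put $E=\sum_je_j$. It suffices to prove $\sigma(H)\le E$. Choose Hamiltonian diffeomorphisms $\phi_{j,v}$, with generating Hamiltonians of Hofer length less than $e_j$, such that:
\begin{itemize}
\item in case (i), $\phi_{j,v}(K)$ is disjoint from $\supp\rho_{j,v}$;
\item in case (ii), $\phi_{j,v}$ displaces $K\cap\supp\rho_{j,v}$.
\end{itemize}
Fix $R>E$. By a \emph{partial sum} we mean the sum of some of the functions $R\rho_{j,v}$. The flow of a partial sum is complete, being a composition of commuting complete flows. It preserves every $\supp\rho_{j,v}$. In case (ii) it also preserves $K$.

\medskip\noindent\textbf{Step 1: Reduction to a closed manifold.}
If $M$ is closed, put $\chi=1$. If $M=\R^{2n}$, consider all trajectories of partial sums which start in $K$ or in some $\phi_{j,v}(K)$, for times in $[-1,1]$. Choose an open ball containing these trajectories and the supports of the chosen Hamiltonians. Let $\chi\colon\R^{2n}\to[0,1]$ be compactly supported and equal to $1$ on this ball. Replace $M$ by any torus large enough to contain $\supp\chi$. Multiplication by $\chi$ does not alter the trajectories just listed, and these are the only trajectories of partial sums we will use.

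\medskip\noindent\textbf{Step 2: The Hamiltonians.}
Divide $S^1$ into three consecutive intervals $I_1,I_2,I_3$. For $i=1,3$ choose $\beta_i\ge0$ supported inside $I_i$ with $\int\beta_i=1$. Put
\[
h=\beta_1H\,,\qquad g_{j,v}=R\beta_3\chi\rho_{j,v}\,,\qquad g_j=\sum_vg_{j,v}\,,\qquad g_{m+1}=R\beta_3-\sum_{j=1}^mg_j\,,
\]
and
\[
F_j=-h+g_1+\dots+g_{j-1}\qquad(1\le j\le m+1)\,.
\]
Note that $g_{m+1}\ge0$, and that $g_{m+1}$ vanishes near $K\times S^1$.

Reparametrize the Hamiltonian generating $\phi_{j,v}$ so that it acts during $I_2$, and add a suitable function of time. We obtain a Hamiltonian $D_{j,v}$ generating $\phi_{j,v}$, and a function of time $b_{j,v}$, both supported over $I_2$, with
\[
0\le D_{j,v}\le b_{j,v}\,,\qquad\int b_{j,v}<e_j\,.
\]

\medskip\noindent\textbf{Step 3: The orbits.}
We claim that the hypothesis of the localization property holds for each of the following:
\begin{enumerate}
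\item[(a)] $(F_j+D_{j,v};\,h,\,g_{j,v})$, for $j\le m$;
\item[(b)] $(F_j;\,h,\,g,\,g')$, where $j\le m$ and $g,g'$ are the sums of the $g_{j,v}$ over two disjoint subsets of $V_j$;
\item[(c)] $(F_{m+1};\,h,\,g_{m+1})$.
\end{enumerate}
Let $x$ be a $1$-periodic orbit of a vertex, and suppose that it meets $h$. During $I_1$ the vertex equals $-h$ or $0$, and both flows preserve $K$. Hence $x$ lies in $K$ throughout $I_1$.

Consider (a) in case (i). At the start of $I_3$ the orbit is in $\phi_{j,v}(K)$, hence outside $\supp\rho_{j,v}$. During $I_3$ it follows a partial sum, so it stays outside. Thus $x$ does not meet $g_{j,v}$.

Consider (a) in case (ii), and suppose that $x$ also meets $g_{j,v}$. The end of $I_3$ is the start of $I_1$, so $x$ is in $K$ at that moment. The sets $K$ and $\supp\rho_{j,v}$ are preserved by partial sums and by $H$. Hence $x$ lies in their intersection throughout $I_3\cup I_1$, and in particular at both ends of $I_2$. This contradicts the choice of $\phi_{j,v}$.

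In (b) the orbit is constant during $I_2$, and during $I_3$ it follows a partial sum starting in $K$. The sets $\supp\rho_{j,v}$, $v\in V_j$, are invariant and disjoint. So $x$ cannot meet both $g$ and $g'$.

In (c) both possible Hamiltonians on $I_3$ equal $R\beta_3$ near $K$. The orbit therefore stays at a point of $K$, and it does not meet $g_{m+1}$. The claim is proved.

\medskip\noindent\textbf{Step 4: Perturbation.}
Only finitely many Hamiltonians occur as vertices in this proof. We add the same Hamiltonian $\kappa$ to all of them. For generic $\kappa$ they all become nondegenerate. If $\kappa$ is sufficiently $C^2$-small, the conclusions of Step 3 persist. Indeed, otherwise the Arzel\`a--Ascoli theorem would produce, as $\kappa\to0$, an unperturbed orbit meeting all the relevant closed supports.

\medskip\noindent\textbf{Step 5: Torsion.}
By (a), localization and stability, $T^{e_j}$ annihilates $\cH(\kappa+F_j;h,g_{j,v})$. By (b), localization and repeated splitting,
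\[
\cH(\kappa+F_j;h,g_j)\cong\bigoplus_{v\in V_j}\cH(\kappa+F_j;h,g_{j,v})\,,
\]
so $T^{e_j}$ annihilates this module as well. By (c), $\cH(\kappa+F_{m+1};h,g_{m+1})=0$.

Now $F_{j+1}=F_j+g_j$ and $g_1+\dots+g_{m+1}=R\beta_3$. Subadditivity shows that $T^E$ annihilates $\cH(\kappa-h;h,R\beta_3)$. Since $E<R$, normalization gives
\[
\ell(\kappa)\le\ell(\kappa-h)+E\,.
\]
Letting $\kappa\to0$, we obtain $\sigma(H)=-\ell(-h)\le E$. For $M=\R^{2n}$ this holds on all sufficiently large tori, which completes the proof. \qed

\section{Proof of Proposition \ref{p:props}}\label{s:props}

We use the following facts from the construction of Floer cubes on a closed symplectic manifold; see \cite[Section 3]{Va} and \cite[Sections 4.7, 4.8]{DGPZ}.
\begin{enumerate}
\item[(F1)] A monotone cube $Q$ of Hamiltonians with nondegenerate vertices, together with auxiliary data, defines a cube of Floer complexes with total complex $C(Q)$. If $Q\le Q'$ at every vertex, the two cubes extend to a cube of one dimension more. Its total complex is the cone of a continuation map $C(Q)\to C(Q')$. Continuation maps are unique up to homotopy, and compose up to homotopy.
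\item[(F2)] All matrix coefficients are counts of solutions weighted by $T$ raised to the topological energy. This energy is nonnegative. It vanishes only for solutions which do not depend on the cylindrical coordinate $s$. Regular solutions are counted in the usual way.
\end{enumerate}

\noindent\textbf{(Localization):} This is the argument of \cite[Section 4.1]{Va}, applied to a cube of any dimension. Reduce $C(F;u_1,\dots,u_r)$ modulo the maximal ideal of $\Lambda_{\ge0}$. By (F2) only $s$-independent solutions survive. So the reduced complex is a direct sum, over loops $x$, of subcomplexes $C_x$ spanned by the copies of $x$ at the various vertices.

Fix $x$ and choose $i$ such that $x$ does not meet $u_i$. The Hamiltonians at the two ends of any edge in direction $i$ agree near the graph of $x$. Hence $x$ is an orbit of both or of neither. In the first case the constant solution is regular and contributes $\pm1$. Thus $C_x$ is the cone, in direction $i$, of a triangular map with invertible diagonal, and it is acyclic.

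The reduced complex is therefore contractible. Lift a contraction to an endomorphism $k$ of the original complex, which is free of finite rank. The null-homotopic chain map $\partial k+k\partial$ is the identity modulo the maximal ideal, so it is invertible. Hence the original complex is acyclic.

\medskip
The same argument shows that a continuation map between two cubes with the same vertices is a homotopy equivalence. So $\cH$ is independent of the auxiliary data. The continuation map $C(Q)\to C(Q)$ is idempotent up to homotopy by (F1), and therefore homotopic to the identity. Adding a function of time $b\ge0$ does not change the Floer equations, and it increases the energy of each continuation solution by $\int b$. Consequently
\begin{equation}\label{e:shift}
C(Q+b)=C(Q)\,,\quad\text{and the continuation map }C(Q)\to C(Q+b)\text{ is homotopic to }T^{\int b}.
\end{equation}
Below we write $A(F)=C(F;h)$, so that $C(F;h,g)$ is the cone of $A(F)\to A(F+g)$.

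\medskip\noindent\textbf{(Subadditivity):} Apply the octahedral axiom to $A(F)\to A(F+g)\to A(F+g+g')$. We get a sequence
\[
\cH(F;h,g)\longrightarrow\cH(F;h,g+g')\longrightarrow\cH(F+g;h,g')
\]
which is exact in the middle. The claim follows.

\medskip\noindent\textbf{(Splitting):} The complex $C(F;h,g,g')$ is the total complex of a homotopy commutative square with corners $A(F)$, $A(F+g)$, $A(F+g')$ and $A(F+g+g')$. Let $Z$ be the double mapping cylinder of
\[
A(F+g)\longleftarrow A(F)\longrightarrow A(F+g')\,,
\]
containing $A(F)$ as its middle section. The square defines a map $Z\to A(F+g+g')$ whose restriction to $A(F)$ is homotopic to the continuation map. Acyclicity of the square means that this map is a quasi-isomorphism. So $C(F;h,g+g')$ is quasi-isomorphic to $Z/A(F)$, which is the direct sum of the cones of the two displayed maps.

\medskip\noindent\textbf{(Stability):} By (F1) and \eqref{e:shift}, multiplication by $T^{\int b}$ on $\cH(F;h,g)$ is the composition
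\[
\cH(F;h,g)\longrightarrow\cH(F+D;h,g)\longrightarrow\cH(F+b;h,g)=\cH(F;h,g)\,.
\]
The middle module is zero.

\medskip\noindent\textbf{(Normalization):} Put $R=\int b$ and $N=\cH(F;h)$. By \eqref{e:shift}, $C(F;h,b)$ is the cone of $T^R$ acting on $A(F)$. Hence $N/T^RN$ embeds into $\cH(F;h,b)$, and
\[
T^\lambda N\subset T^RN=T^{R-\lambda}(T^\lambda N)\,.
\]
The module $N$ is finitely generated, because a matrix over a valuation ring has a Smith normal form. By Nakayama's lemma, $T^\lambda N=0$.

The exact sequence $HF(F)\to HF(F+h)\to N$ now shows that $T^\lambda HF(F+h)$ lies in the image of $HF(F)$. Continuation is an isomorphism over $\Lambda$ and takes $1_F$ to $1_{F+h}$. So if $T^{-\mu}1_{F+h}$ comes from $HF(F+h)$, then $T^{\lambda-\mu}1_F$ comes from $HF(F)$. This gives $\ell(F)\ge\ell(F+h)-\lambda$. \qed

\section{Waists, barriers and tori}\label{s:appl}

\subsection{Proof of Theorem \ref{t:waist}}

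We use Milnor's lemma \cite[Lemma 2.4]{Pa}: every open cover of a compact metric space of dimension at most $d$ has a finite open refinement consisting of $d+1$ families of pairwise disjoint sets. Apply it to $f(K)$, shrink the refinement to a closed cover, and thicken it in $Y$. We see that any cover $(O_y)$ of $f(K)$ by open subsets of $Y$ has a finite refinement $(O_{j,v})$, $1\le j\le d+1$, by open subsets of $Y$ which are disjoint for fixed $j$.

Choose nonnegative $\bar\rho_{j,v}\in C_c^\infty(\bar f^{-1}(O_{j,v}))$ whose sum is at most $1$ and equals $1$ near $\Phi(K)$. Then $\rho_{j,v}=\bar\rho_{j,v}\circ\Phi$ is a commuting partition of unity near $K$ with $d+1$ layers.

\smallskip
(i) Suppose that the claim fails. For each $y\in f(K)$ choose $\phi_y$ with $\|\phi_y\|<c(K)/(d+1)$ and $\phi_y(K)\cap f^{-1}(y)=\varnothing$. Put $O_y=Y\setminus f(\phi_y(K))$, an open neighborhood of $y$. In the partition constructed above, each $\supp\rho_{j,v}$ is disjoint from some $\phi_y(K)$. The partition is finite, so the right-hand side of \eqref{e:cap} is strictly less than $c(K)$. This is a contradiction.

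\smallskip
(ii) Suppose that the claim fails. For each $y\in f(K)$ choose $\phi_y$ with $\|\phi_y\|<c(K)/(d+1)$ displacing $K\cap f^{-1}(y)$. We may assume $Q=\Phi(K)$. As $\Phi$ is proper, $\phi_y$ displaces $\Phi^{-1}(N_y)$ for some open neighborhood $N_y$ of $Q\cap\bar f^{-1}(y)$. Put $O_y=Y\setminus\bar f(Q\setminus N_y)$ and form the partition as above.

Each $Q\cap\supp\bar\rho_{j,v}$ lies in some $N_y$. This remains true if $Q$ is replaced by a small compact neighborhood $Q'$, near which the $\bar\rho_{j,v}$ still add up to $1$. Theorem \ref{t:main}(ii) bounds $\sigma(\eta\circ\Phi)$, for all $\eta\ge0$ supported in $Q'$, by one constant smaller than $c(K)$. Every function supported in a sufficiently small neighborhood of $K$ lies below such an $\eta\circ\Phi$. This contradicts the definition of $c(K)$.

\smallskip
Finally, the image of $d\Phi^*$ is isotropic at every point, so $d\Phi$ has rank at most $n$. By the Sard--Federer theorem \cite[3.4.3]{Fe}, $\Phi(K)$ has zero $(n+1)$-dimensional Hausdorff measure. Hence its covering dimension is at most $n$ \cite[Theorem VII.2]{HW}. The argument above, applied to $\Phi$ in place of $f$, gives a fiber of $\Phi$ satisfying the bound with $d=n$. This fiber is contained in a fiber of $f$. \qed

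\subsection{Proof of Theorem \ref{t:ball}}\label{ss:ball}

We will repeatedly cut off a Hamiltonian on $\R^{2n}$ outside the trace of a compact set under its flow. This does not increase the Hofer length, provided that $0$ lies between the minimum and the maximum of the Hamiltonian.

\begin{lemma}\label{l:disk}
Let $(q,p)$ be a conjugate pair of linear Darboux coordinates on $\R^{2n}$, and let $\Delta\subset\R^2$ be a closed disk or square of area $s$. Then $e(K,\{(q,p)\in\Delta\})\le s$ for every compact $K$.
\end{lemma}

\begin{proof}
Choose a Hamiltonian diffeomorphism $\psi$ of $\R^2$ which displaces $\Delta$, with $\|\psi\|<s+\epsilon$. The complement of $\Delta$ is connected and has infinite area. So there is a Hamiltonian diffeomorphism $\theta$, supported in this complement, which moves the topological disk $\psi(\Delta)$ off the $(q,p)$-projection of $K$. Then $\theta\psi\theta^{-1}$ has the same norm as $\psi$ and moves $\Delta$ off this projection. Take its inverse, multiply by the identity of $\R^{2n-2}$, and cut off.
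\end{proof}

The lower bound in Theorem \ref{t:ball} is Theorem \ref{t:waist}(i). For the upper bound, consider the fiber of $f=(\pi|z_1|^2,\dots,\pi|z_{d-1}|^2,q_d)$ over $(x_1,\dots,x_{d-1},t)$.

If some $x_i\le a/(d+1)$, Lemma \ref{l:disk} applies. Otherwise
\[
s:=a-\sum_ix_i\le\frac{2a}{d+1}\,.
\]
If $s<0$ the fiber misses the ball. If not, the points of $B(a)$ with $\pi|z_i|^2=x_i$ for all $i<d$ have $z_d$ in the centered disk of area $s$.

Choose a monotone function of $p_d$, taking the value $0$, whose slope in absolute value slightly exceeds the half-width of this disk at each height $p_d$. It can be chosen with oscillation less than $s/2+\epsilon$. Its time-one map preserves the coordinates $z_i$, $i\ne d$. Depending on the sign of the function, it shears the disk into $\{q_d<0\}$ or into $\{q_d>0\}$. One of the two choices separates $B(a)$ from the fiber. So the separation energy is at most $s/2\le a/(d+1)$.

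For the last assertion, let $\Phi=(\pi|z_1|^2,\dots,\pi|z_n|^2)$, and let $f$ consist of its first $d\le n-1$ components. The set $B(a)\cap f^{-1}(x_1,\dots,x_d)$ projects into a disk of area $x_i$ in the $i$-th plane, and into a disk of area $a-\sum x_i$ in the $n$-th plane. These $d+1$ areas add up to $a$. So its displacement energy is at most $a/(d+1)$. \qed

\subsection{Proof of Theorems \ref{t:grid} and \ref{t:shadow}}

\begin{proof}[Proof of Theorem \ref{t:grid}]
After a translation, $\Gamma=G\times\dots\times G$ for a single planar grid $G$. Suppose that $\phi(K)\cap\Gamma=\varnothing$. Then $\phi(K)$ misses $N\times\dots\times N$ for a thin closed periodic neighborhood $N$ of $G$. Choose a smooth periodic function $\eta\colon\R^2\to[0,1]$ which vanishes near $G$ and equals $1$ outside $N$. The functions
\[
\rho_0=\prod_{i=1}^n\big(1-\eta(z_i)\big)\,,\qquad \rho_j=\eta(z_j)\prod_{i<j}\big(1-\eta(z_i)\big)\quad(1\le j\le n)
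\]
add up to $1$. Split $\rho_j$, $j\ge1$, into pieces according to the cell of $G$ which contains $z_j$. Keep the finitely many pieces whose supports meet a fixed compact neighborhood of $K$. All these functions commute and have bounded derivatives. We obtain a commuting partition of unity near $K$ with $n+1$ layers.

We have $e(K,\supp\rho_0)\le\|\phi\|$. By Lemma \ref{l:disk}, every other support has separation energy at most $s$. So \eqref{e:cap} gives $c(K)\le\|\phi\|+ns$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:shadow}]
Let $\delta^n>\sum_L\Vol_n(\pr_LK)$. Let $\Gamma$ be the Lagrangian grid of size $\delta^2$ given by $\Gamma=\bigcup_L\pr_L^{-1}(\delta\Z^n)$. Choose $w\in[0,\delta)^{2n}$ uniformly at random. The probability that $\pr_LK$ meets $\pr_Lw+\delta\Z^n$ is at most $\Vol_n(\pr_LK)/\delta^n$. Summing over $L$, we find a translate of $\Gamma$ which misses $K$. By Theorem \ref{t:grid}, $c(K)\le n\delta^2$, which proves the inequality.

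Item (i) follows because there are $2^n$ projections. For (ii), the volume $v_n$ of the unit ball in $\R^n$ satisfies $v_n^{2/n}\le2\pi\exp(1)/n$. Hence
\[
c(K)\le n\Big(2^nv_n\sum_ir_i^n\Big)^{2/n}\le8\pi\exp(1)\Big(\sum_ir_i^n\Big)^{2/n},
\]
and $8\pi\exp(1)<69$.
\end{proof}

\subsection{Proof of Theorem \ref{t:torus}}

Enlarging a set can only shrink the kernel, so it suffices to treat a smooth involutive map $\Phi\colon M\to P$. Suppose that the claim fails. By continuity of \v Cech cohomology, every component $C$ of every fiber then has an open neighborhood $U_C$ on which two constant $1$-forms with Poisson bracket $1$ are exact.

In a compact metric space, a component is the intersection of its open-closed neighborhoods. So each fiber is a finite disjoint union of compact sets, each contained in some $U_C$. It follows that every point of $P$ has a neighborhood whose preimage is a finite disjoint union of open sets, each contained in some $U_C$. Pull back a subordinate partition of unity and split its members along these open sets. We obtain a Poisson commuting partition of unity $\rho_1,\dots,\rho_m$ on $M$, where $\supp\rho_j$ lies in an open set $U_j$ on which constant forms $\alpha_j,\alpha_j'$ with bracket $1$ are exact.

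Pass to the universal cover. There $\alpha_j,\alpha'_j$ are the differentials of a conjugate pair $(q,p)$ of linear Darboux coordinates. On each component of the preimage of $U_j$, the functions $q$ and $p$ differ by constants from the lifts of fixed primitives on $U_j$. These primitives are bounded on $\supp\rho_j$. Split the lift of $\rho_j$ along these components. The support of each piece is then contained in $\{(q,p)\in\Delta\}$ for a square $\Delta$ whose area $s_j$ does not depend on the piece.

Fix linear Darboux coordinates on the cover and a ball $B(a)$. Keep the finitely many pieces whose supports meet $B(a+1)$. They form a commuting partition of unity near $B(a)$ with $m$ layers. By \eqref{e:cap} and Lemma \ref{l:disk},
\[
a\le c(B(a))\le s_1+\dots+s_m\,.
\]
Since $a$ is arbitrary, this is a contradiction. \qed

\end{document}
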